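\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{condition}[theorem]{Condition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\n}{\overline{\nu}}
\newcommand{\rr}{\mathsf{r}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\e}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Optimal Rates for Nonlinear Markov Processes]{Optimal Rates of Convergence for\\ Nonlinear Markov Processes with Jumps}
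\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{nonlinear Markov processes; sublinear semigroup; piecewise constant controls; Nisio semigroup; $G$-normal distribution; Berry--Esseen bound.}

\begin{abstract}
We determine how fast nonlinear Markov processes can be approximated in discrete time. For degenerate controlled diffusions with Lipschitz data and an arbitrary control set, we show that controls which are constant over periods of length $h$ are optimal up to an error of order $h^{1/2}$. This order is sharp. It improves the orders $1/6$ of Krylov and $1/4$ of Jakobsen, Picarelli and Reisinger. It persists for jumps with bounded intensities or dominated L\'evy measures. For general jumps we obtain the order $1/4$ and show that no larger order holds in all dimensions. For Peng's central limit theorem with nondegenerate covariances we prove the Berry--Esseen bound $n^{-1/2}\log n$ in every dimension. The logarithm cannot be omitted in general, but it disappears when the third moments vanish.
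\end{abstract}

\maketitle

\section{Introduction}

The transition operators of a \emph{nonlinear Markov process} form a sublinear semigroup
\[
S_t(\psi)(x)=\sup_{P\in\mathcal C(x)}E^P\big[\psi(X_t)\big],
\]
where $\mathcal C(x)$ consists of semimartingale laws whose differential characteristics stay in a prescribed set, indexed by a parameter $f\in F$. Examples are the $G$-Brownian motion \cite{Peng} and nonlinear L\'evy processes \cite{NN}. For processes with jumps, Criens and Niemann \cite{CN} identified $S_t(\psi)$ with the value of a weak and of a relaxed control problem in the sense of \cite{ENJ}. Under Lipschitz conditions, they also characterized it as the unique viscosity solution of a Hamilton--Jacobi--Bellman equation.

In order to construct or compute such a semigroup, one passes to discrete time. There are two basic ways to do so. The first goes back to Nisio \cite{Nis}, see also \cite{DKN,NR}. If $S^f$ denotes the linear semigroup for a fixed parameter $f$, then
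\begin{equation}\label{eq:nisio}
S_T(\psi)=\lim_{n\to\infty}\Big(\sup_{f\in F}S^f_{T/n}\Big)^n(\psi).
\end{equation}
In other words, the control is kept constant over periods of length $h=T/n$. The second is Peng's central limit theorem \cite{Peng}, in which the Gaussian increments are replaced by general ones.

The speed of both limits has been studied repeatedly. For degenerate diffusions with Lipschitz data, Krylov \cite{K99} bounded the error in \eqref{eq:nisio} by $Ch^{1/6}$, and Jakobsen, Picarelli and Reisinger \cite{JPR} improved this to $Ch^{1/4}$. For the central limit theorem and Lipschitz test functions, Song \cite{Song} obtained the rate $n^{-\alpha/2}$ in the nondegenerate case, where $\alpha\in(0,1)$ is a H\"older exponent from the regularity theory of the $G$-heat equation, see also \cite{FPSS}. Explicit rates, which also cover degenerate cases, were given by Krylov \cite{K20} and by Huang and Liang \cite{HL}. They reach $n^{-1/6}$ in general and $n^{-1/4}$ for vanishing third moments. A semigroup treatment of both problems can be found in \cite{BJKL}. To the best of our knowledge, the optimal exponents have remained open.

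In this paper we show that the optimal exponent is $1/2$ in both problems. For \eqref{eq:nisio} we need neither ellipticity nor any structure on $F$. Jumps do not affect the rate if their intensities are bounded, or if their L\'evy measures have a common majorant. For arbitrary jumps the answer is different: we prove the rate $h^{1/4}$, and we show by an arithmetic example that this is the best exponent valid in all dimensions. For the central limit theorem we assume nondegenerate covariances and finitely many moments, and we obtain the rate $n^{-1/2}\log n$. Some additional factor is needed here, even for two bounded laws on the line with the same variance.

Let us explain the idea for constant coefficients. Write $\cL^f$ for the space-time generator of the L\'evy process $\xi^f$ with parameter $f$, and let $U$ be uniformly distributed on $[0,h]$. By Dynkin's formula, the discrete value function $w$ formally satisfies
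\[
E\big[\cL^f w(t+U,x+\xi^f_U)\big]\le0,\qquad f\in F,
\]
whereas a supersolution of the limiting equation satisfies $\cL^fw\le 0$. The established approach, due to Krylov \cite{K99,K00}, mollifies $w$ at a scale $\e$ and removes the expectation by a Taylor expansion. This costs $h\e^{-3}$ and leads to the order $1/4$. Instead, we construct one mollifier, at a scale $\e$ of order $\sqrt h$, which has the law of $(U,\xi^f_U)$ as a convolution factor for \emph{every} $f$, with a nonnegative cofactor. The mollified function is then an exact supersolution. For the central limit theorem we divide by the heat operator in a similar way.

Apart from Krylov's mollification, we use a variant of his shaking of the coefficients, see also \cite{BJ}. Kernels with compactly supported Fourier transform have been used for Berry--Esseen bounds since the work of Esseen \cite{Ess}.

We state the results on piecewise constant controls in Section~\ref{sec:pc} and those on the central limit theorem in Section~\ref{sec:clt}. Section~\ref{sec:ex} contains the examples that show their sharpness. The mollifier is constructed in Section~\ref{sec:moll}, and the two main theorems are proved in Sections~\ref{sec:pf1} and~\ref{sec:pf2}.

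\section{Piecewise Constant Controls}\label{sec:pc}

\subsection{The Framework}
Fix $d,r\in\mathbb N$, a horizon $T>0$, a nonempty measurable space $F$ and a Lusin space $L$ with a $\sigma$-finite measure $\n$. Let $b$, $\sigma$ and $g$ be measurable functions on $F\times[0,T]\times\bR^d$ with values in $\bR^d$, $\bR^{d\times r}$ and $\bR$, and let $k\colon F\times[0,T]\times\bR^d\times L\to\bR^d$ be measurable. We collect these coefficients in
\[
\cc(f,t,x):=\big(b(f,t,x),\sigma(f,t,x),g(f,t,x),k(f,t,x,\cdot)\big),
\]
and we write $|\cc|$ for the norm of the Hilbert space $\bR^d\times\bR^{d\times r}\times\bR\times L^2(\n;\bR^d)$.

\begin{condition}\label{cond:1}
There is a constant $K\ge1$ such that $\psi\colon\bR^d\to\bR$ is $K$-Lipschitz and, for all $f\in F$, $s,t\in[0,T]$ and $x,y\in\bR^d$,
\[
|\cc(f,t,x)|\le K,\qquad |\cc(f,t,x)-\cc(f,s,y)|\le K\big(|t-s|^{1/2}+|x-y|\big).
\]
\end{condition}

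A \emph{control} is an $F$-valued predictable process $(f_t)$ on a stochastic basis that carries an $r$-dimensional Brownian motion $W$ and a Poisson random measure $\mathfrak p$ with compensator $\mathfrak q=dt\otimes\n$. Under Condition~\ref{cond:1}, the equation
\begin{equation}\label{eq:sde}
dX_t=b(f_t,t,X_t)\,dt+\sigma(f_t,t,X_t)\,dW_t+\int k(f_t,t,X_{t-},z)\,(\mathfrak p-\mathfrak q)(dt,dz)
\end{equation}
has a unique solution with $X_0=x$. The \emph{value function} is
\[
v(x):=\sup E\Big[\psi(X_T)+\int_0^Tg(f_t,t,X_t)\,dt\Big],
\]
where the supremum runs over all controls.

Let $h=T/n\le1$ and $t_j:=jh$ for $j\in\bZ$. An \emph{$h$-step control} takes a single $\mathcal F_{t_j}$-measurable value on each interval $(t_j,t_{j+1}]$. We write $v_h$ for the supremum over these controls. If $g=0$ and the coefficients do not depend on time, then $v_h$ is the $n$-th term in \eqref{eq:nisio}, see \eqref{eq:dp} below.

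\subsection{The Rate of Convergence}
Let $\nu_{f,t,x}$ be the image of $\n$ under $k(f,t,x,\cdot)$, restricted to $\bR^d\setminus\{0\}$. Fix any measure $\nu^*$ on $\bR^d$ with $\int|z|^2\,\nu^*(dz)\le K^2$, where $\nu^*=0$ is allowed, and set
\[
\Lambda(\e):=\sup_{f,t,x}\,(\nu_{f,t,x}-\nu^*)^+\big(\{|z|>\e\}\big),\qquad\e>0 .
\]
Thus, $\Lambda(\e)$ bounds the intensity of those jumps larger than $\e$ that are not dominated by $\nu^*$. The function $\Lambda$ is nonincreasing and $\Lambda(\e)\le K^2\e^{-2}$. Our first main result is the following.

\begin{theorem}\label{thm:1}
Suppose that Condition~\ref{cond:1} holds. There is a constant $C$, depending only on $d$, $K$ and $T$, such that
\[
0\le v(x)-v_h(x)\le C\Big(\e+\frac{h\Lambda(\e)}{\e}\Big)\qquad\text{for all }x\in\bR^d\text{ and }\e\ge\sqrt h .
\]
\end{theorem}

The choices $\e=h^{1/2}$ and $\e=h^{1/(2+\alpha)}$ give explicit rates.

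\begin{corollary}\label{cor:1}
Suppose that Condition~\ref{cond:1} holds.
\begin{enumerate}
\item[\textup{(i)}] If $\Lambda$ is bounded, then $\|v-v_h\|_\infty=O(h^{1/2})$. This is the case if there are no jumps, if the jump intensities are bounded, or if $\nu_{f,t,x}\le\nu^*$ for all $(f,t,x)$.
\item[\textup{(ii)}] If $\Lambda(\e)=O(\e^{-\alpha})$ for some $\alpha\in(0,2]$, then $\|v-v_h\|_\infty=O(h^{1/(2+\alpha)})$.
\item[\textup{(iii)}] In all cases, $\|v-v_h\|_\infty\le Ch^{1/4}$.
\end{enumerate}
\end{corollary}

The exponent in (i) is optimal by Proposition~\ref{prop:half}. The exponent in (iii) is the best one that holds in all dimensions, by Proposition~\ref{prop:quarter}. We do not know whether the exponent in (ii) is optimal for $\alpha<2$.

\begin{remark}
Part (i) covers the Markovian version of the double exponential model from \cite[Section~4]{CN}. It also allows for jumps of infinite variation. For instance, let $\n(dz)=|z|^{-d-\alpha}1_{\{|z|\le1\}}dz$ with $\alpha\in(0,2)$, and let $k=\kappa(f,t,x)z$ for a bounded matrix $\kappa$ with bounded inverse. Then all $\nu_{f,t,x}$ are dominated by a multiple of $|z|^{-d-\alpha}dz$ on a fixed ball.
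\end{remark}

\begin{remark}
The boundedness and global Lipschitz conditions of \cite[Section~3]{CN} imply our assumptions on $\cc$, once the compensator of the large jumps is moved into the drift. Our upper bound for $v$ comes from It\^o's formula for a smooth supersolution. It therefore applies equally to relaxed control rules and, for $g=0$, to all laws in $\mathcal C(x)$. On the other hand, $v_h$ is approached by feedback controls, and their laws belong to $\mathcal C(x)$. Hence, for Lipschitz data, Theorem~\ref{thm:1} is a quantitative form of the identity between the three value functions in \cite[Theorem~5.1]{CN}, and it requires no convexity.
\end{remark}

\section{The Central Limit Theorem}\label{sec:clt}
Let $\cM$ be a nonempty set of centered probability measures on $\bR^d$, and write $a_\mu$ for the covariance matrix of $\mu\in\cM$. For Lipschitz functions $\psi$, define
\[
I_n(\psi)(x):=\sup_{\mu\in\cM}\int\psi\big(x+n^{-1/2}\xi\big)\,\mu(d\xi).
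\]
Then $I_n^n(\psi)(0)$ is the sublinear expectation of $\psi(n^{-1/2}(\xi_1+\dots+\xi_n))$ for random vectors that are independent and identically distributed in the sense of Peng, with distribution $\sup_{\mu\in\cM}E^\mu$. The limit is described by the semigroup
\[
S_t(\psi)(x):=\sup E\Big[\psi\Big(x+\int_0^t\sqrt{a_s}\,dW_s\Big)\Big],
\]
where $(a_s)$ runs through the predictable processes with values in $\{a_\mu\colon\mu\in\cM\}$. This is the semigroup of the $G$-heat equation for $G(A)=\frac12\sup_\mu\tr[a_\mu A]$, and $\psi\mapsto S_1(\psi)(0)$ is the \emph{$G$-normal distribution}, see \cite{DHP,Peng}.

\begin{condition}\label{cond:2}
There are $K\ge1$ and $q\in\{3,4\}$ such that, for all $\mu\in\cM$,
\[
a_\mu\ge K^{-1}\operatorname{Id},\qquad\int|\xi|^{d+q}\,\mu(d\xi)\le K .
\]
If $q=4$, all moments of order three of all $\mu\in\cM$ vanish.
\end{condition}

\begin{theorem}\label{thm:2}
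Suppose that Condition~\ref{cond:2} holds. There is a constant $C$, depending only on $d$ and $K$, such that for all $n\ge2$ and all $1$-Lipschitz functions $\psi$,
\[
\big\|I_n^n(\psi)-S_1(\psi)\big\|_\infty\le
\begin{cases}Cn^{-1/2}\log n,&q=3,\\ Cn^{-1/2},&q=4.\end{cases}
\]
\end{theorem}

The order $n^{-1/2}$ cannot be improved even in the linear case, as one sees from the simple random walk and $\psi=\operatorname{dist}(\cdot,n^{-1/2}\bZ)$. By Proposition~\ref{prop:log}, the bound $Cn^{-1/2}$ is false for $q=3$. We do not claim that the power of the logarithm or the number of moments is optimal, and the theorem says nothing about degenerate covariances.

\section{Examples: Sharpness of the Rates}\label{sec:ex}

\subsection{Diffusions}
\begin{proposition}\label{prop:half}
Let $d=T=1$, $F=\{0,1\}$, $b=k=0$, $\sigma=f$, $g=-(1-f)(|x|\wedge1)$ and $\psi(x)=-|x|$. Then $\|v-v_h\|_\infty\ge c\sqrt h$ for all $h=1/n$, where $c:=E|1+W_1|-1\in(0,1)$.
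\end{proposition}
\begin{proof}
By Jensen's inequality, no control yields more than $\psi(x)$. This value is attained by using $f=1$ until $X$ hits zero and $f=0$ afterwards. Hence, $v=\psi$.

Now start an $h$-step control at $x=\sqrt h$. The state does not move until $f=1$ is used for the first time. In that step, $|X|$ increases by $c\sqrt h$ in conditional mean, and it is a submartingale afterwards. If $f=1$ is never used, the running reward is $-\sqrt h$. In either case at least $c\sqrt h$ is lost.
\end{proof}

\subsection{Jumps}
In the next example the control has to be updated after every jump, and a missed update can hardly be repaired.

\begin{proposition}\label{prop:quarter}
Let $d$ be even, $\alpha\in(0,2]$ and $T=1$. For arbitrarily small $h$, there are data that satisfy Condition~\ref{cond:1} with $K=\sqrt d$, as well as $\Lambda(\e)\le d\e^{-\alpha}$ with $\nu^*=0$, such that
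\[
v(0)-v_h(0)\ge\tfrac1{15}\,h^{\frac1{2\alpha}+\frac1d}.
\]
\end{proposition}
\begin{proof}
Let $p$ be an odd prime, and put $N:=p^{d/2}$, $h:=N^{-2}$ and $\eta:=N^{-1/\alpha}/p=h^{\frac1{2\alpha}+\frac1d}$. Identify $(\bZ/p\bZ)^d$ with the additive group $\mathbb F_N^2$, and consider the classical Sidon set
\[
\Sigma:=\{(s,s^2)\colon s\in\mathbb F_N\}.
\]
A nonzero element has at most one representation as a difference of two elements of $\Sigma$. Thus, if $Z$ is uniformly distributed on $\Sigma$,
\begin{equation}\label{eq:sidon}
P(w+Z\in\Sigma)\le1/N\qquad\text{for all }w\ne0 .
\end{equation}

Take $F:=\Sigma$ and $b=\sigma=g=0$. Under the parameter $f$, the state jumps at rate $N$ by $\eta\zeta$, where $\zeta\in\bZ^d$ is obtained as follows. Draw $Z$ uniformly from $\Sigma$. If $l\in\{0,\dots,p-1\}$ represents a coordinate of $Z-f$, then the corresponding coordinate of $\zeta$ equals $l-p$ with probability $l/p$, and $l$ otherwise. This can be realized on $L=\Sigma\times[0,1]^d$ with a coefficient $k$ that depends only on $(f,z)$. The jumps are centered, so there is no compensator. They are bounded by $\sqrt d\,N^{-1/\alpha}$, which gives the bounds on $\cc$ and $\Lambda$.

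Started at zero, $X$ stays in $\eta\bZ^d$. The process $\vartheta:=X/\eta\bmod p$ jumps at rate $N$ from $\vartheta$ to $\vartheta-f+Z$. Let $A$ be the set of all $x\in\eta\bZ^d$ with $x/\eta\bmod p\in\Sigma$, and put $\psi:=-(\operatorname{dist}(\cdot,A)\wedge\eta)$. Then
\[
E[\psi(X_1)]=-\eta\,P(\vartheta_1\notin\Sigma).
\]
The control $f_t=\vartheta_{t-}$ keeps $\vartheta$ in $\Sigma$, so that $v(0)=0$.

Consider an $h$-step control, and let $q_j:=P(\vartheta_{t_j}\notin\Sigma)$. Outside $\Sigma$ we have $\vartheta\ne f$, so by \eqref{eq:sidon} the process enters $\Sigma$ at rate at most one. Next, suppose that exactly two jumps occur in a step. With probability at least $1-1/N$, the first one leads to a state different from $f$. In that case, by \eqref{eq:sidon}, the second one ends outside $\Sigma$ with probability at least $1-1/N$. Since
\[
\tfrac12e^{-Nh}(Nh)^2(1-1/N)^2\ge h/8,
\]
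we obtain $q_{j+1}\ge(1-h)q_j+(1-q_j)h/8$. Hence, $q_n\ge\frac19(1-e^{-9/8})\ge\frac1{15}$.
\end{proof}

In particular, for every $\alpha>1$ there is no uniform bound of order $h^{1/2}$ in high dimensions.

\subsection{Uncertain Skewness}
\begin{proposition}\label{prop:log}
Let $d=1$, and let $\cM$ consist of the laws of $\xi$ and $-\xi$, where $\xi$ is bounded and centered, $E[\xi^2]=1$ and $E[\xi^3]>0$. Then
\[
\sup_{\psi\ 1\text{-Lipschitz}}\ \liminf_{n\to\infty}\sqrt n\,\big(I_n^n(\psi)(0)-S_1(\psi)(0)\big)=\infty .
\]
\end{proposition}
\begin{proof}
Let $\psi$ be a trigonometric polynomial, $u(t,x):=E[\psi(x+W_{1-t})]$ and $h:=1/n$. By Taylor's theorem,
\[
E\big[u(t+h,x\pm\sqrt h\,\xi)\big]-u(t,x)=\pm\tfrac16E[\xi^3]\,h^{3/2}\,\partial_x^3u(t,x)+O(h^2).
\]
Choose the favorable sign in each step. The resulting martingale has conditional variances $h$ and converges in law to a Brownian motion. Therefore, the lower limit in the statement is at least $\frac16E[\xi^3]\,\mathcal J(\psi)$, where
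\[
\mathcal J(\psi):=\int_0^1E|\partial_x^3u(t,W_t)|\,dt .
\]

For integers $J\ge1$ and $\lambda\ge3$, define $\psi$ through the Riesz product
\[
\psi'(x):=\operatorname{Im}\prod_{j=1}^J\big(1+iJ^{-1/2}\cos(\lambda^jx)\big).
\]
Then $|\psi'|\le\sqrt e$. All frequencies of $\psi'$ are nonzero multiples of $\lambda$, and the Fourier coefficients at $\pm\lambda^j$ equal $\frac12J^{-1/2}$. Hence, for fixed $J$ and uniformly in $t\in[\frac12,1]$,
\[
E\big[-\partial_x^3u(t,W_t)\cos(\lambda^jW_t)\big]=\tfrac12J^{-1/2}\lambda^{2j}e^{-\lambda^{2j}(1-t)/2}+O\big(\lambda^{2J}e^{-\lambda^2/4}\big).
\]
Integrate this over $\lambda^{-2j}\le1-t\le2\lambda^{-2j}$. These intervals are disjoint, so summing over $j$ gives $\liminf_{\lambda\to\infty}\mathcal J(\psi)\ge(e^{-1/2}-e^{-1})\sqrt J$. As $J$ is arbitrary, the claim follows.
\end{proof}

\section{A Mollifier with Many Factors}\label{sec:moll}
For $y=(\tau,\zeta)\in\bR\times\bR^d$, we set
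\[
\|y\|:=|\tau|^{1/2}+|\zeta|,\qquad\rr(y):=1+\|y\|,\qquad m_q:=\rr^{-d-q},\quad q\in\{3,4,5\}.
\]
The function $\|\cdot\|$ is subadditive, and the set $\{\|y\|\le s\}$ has volume proportional to $s^{d+2}$. Consequently,
\begin{equation}\label{eq:tail}
\int_{\{\rr\ge s\}}m_q\,dy\le Cs^{2-q}\quad(s\ge1),\qquad m_q*m_q\le Cm_q .
\end{equation}
For the second inequality, note that $\rr(z)\ge\rr(y)/2$ or $\rr(y-z)\ge\rr(y)/2$.

We call a continuous integrable function $m\colon\bR^{1+d}\to(0,\infty)$ a \emph{weight} if
\begin{equation}\label{eq:weight}
m(y-z)\le\rr(z)^{d+5}\,m(y),\qquad y,z\in\bR^{1+d}.
\end{equation}
Each $m_q$ is a weight, and so is its convolution with any nonzero finite measure. Let $\bB_m$ be the space of all continuous real functions $\phi$ such that
\[
\|\phi\|_m:=\sup|\phi|/m<\infty
\]
and the Fourier transform of $\phi$ is supported in the closed unit ball. This is a Banach space, continuously embedded in $L^1$. We fix a real Schwartz function $\chi$ whose Fourier transform equals one on the unit ball. Then $\phi=\chi*\phi$ for all $\phi\in\bB_m$.

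\begin{lemma}\label{lem:moll}
Let $m$ be a weight.
\begin{enumerate}
\item[\textup{(i)}] Every $\phi\in\bB_m$ is smooth, and $\|\partial^\beta\phi\|_m\le C_\beta\|\phi\|_m$ for every multi-index $\beta$.
\item[\textup{(ii)}] There are $\theta\in(0,\frac12)$ and a probability density $\rho\in\bB_m$ with the following property. For every linear operator $Q$ on $\bB_m$ with $\|Q\|\le\theta$, the functions $(1+Q)\rho$ and $(1+Q)^{-1}\rho$ are nonnegative, and their norms are at most $C/\int m$.
\end{enumerate}
The constants $C$ and $\theta$ depend only on $d$, and $C_\beta$ depends only on $d$ and $\beta$.
\end{lemma}
\begin{proof}
Since $\partial^\beta\phi=\partial^\beta\chi*\phi$, part (i) follows from \eqref{eq:weight} with $C_\beta=\int|\partial^\beta\chi|\,\rr^{d+5}$.

Let $\chi_0$ be a Schwartz probability density whose Fourier transform is supported in the unit ball. For instance, take the normalized square of a real Schwartz function whose Fourier transform is supported in the ball of radius $\frac12$. Put $\rho:=(m*\chi_0)/\int m$. By \eqref{eq:weight}, we also have $m(y-z)\ge\rr(z)^{-d-5}m(y)$. Therefore,
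\[
c_1m\le m*\chi_0\le c_2m,\qquad c_1:=\int\chi_0\,\rr^{-d-5},\quad c_2:=\int\chi_0\,\rr^{d+5}.
\]
By the Neumann series, $|(1+Q)^{\pm1}\rho-\rho|\le2\theta\|\rho\|_m\,m\le2\theta(c_2/c_1)\rho$. It suffices to take $\theta:=c_1/(4c_2)$.
\end{proof}

Given a scale $\e>0$, a measurable function $w$ on $\bR^{1+d}$ and a kernel $\phi$, we write
\begin{equation}\label{eq:smooth}
w^\phi(t,x):=\int w(t+\e^2\tau,x+\e\zeta)\,\phi(\tau,\zeta)\,d\tau\,d\zeta .
\end{equation}

\section{Proof for Piecewise Constant Controls}\label{sec:pf1}
In this section, $C$ denotes constants that depend only on $d$, $K$ and $T$. We assume that $\sqrt h\le\e\le1$. For $(f,t,x)\in F\times[0,T]\times\bR^d$, let $\xi^{f,t,x}$ be the L\'evy process, started at zero, that results from freezing the coefficients of \eqref{eq:sde} at $(f,t,x)$. Its space-time generator is
\begin{align*}
\cL^{f,t,x}\varphi(s,y):={}&\partial_s\varphi(s,y)+\langle b(f,t,x),\nabla\varphi(s,y)\rangle+\tfrac12\tr\big[\sigma\sigma^*(f,t,x)\nabla^2\varphi(s,y)\big]\\
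&+\int\big[\varphi(s,y+z)-\varphi(s,y)-\langle z,\nabla\varphi(s,y)\rangle\big]\,\nu_{f,t,x}(dz).
\end{align*}
We first turn $v_h$ into an approximate discrete supersolution for all of these processes at once. Then we factorize the mollifier.

\subsection{A Discrete Supersolution}
Let $X^{f,j,x}$ solve \eqref{eq:sde} with the constant control $f$, started from $x$ at time $t_j$. Define $u_n:=\psi$ and
\begin{equation}\label{eq:dp}
u_j(x):=\sup_{f\in F}E\Big[u_{j+1}\big(X^{f,j,x}_{t_{j+1}}\big)+\int_{t_j}^{t_{j+1}}g\big(f,s,X^{f,j,x}_s\big)\,ds\Big],\qquad0\le j<n .
\end{equation}
By It\^o's formula and Gronwall's lemma, $E|X_s^{f,j,x}-X_s^{f,j,y}|^2\le e^{Ch}|x-y|^2$ on $[t_j,t_{j+1}]$. Backward induction shows that the expectation in \eqref{eq:dp} is $C$-Lipschitz in $x$, uniformly in $f$ and $j$. In particular, nearly optimal parameters can be chosen to be constant on small cubes. Hence, for $i\le j$, the number $u_i(x)$ is the supremum of $E[u_j(X_{t_j})+\int_{t_i}^{t_j}g\,ds]$ over the $h$-step controls started at $(t_i,x)$. As $E|X_t-X_s|^2\le C|t-s|$ for every control, we conclude that
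\begin{equation}\label{eq:ureg}
v_h=u_0,\qquad|u_i(x)-u_j(y)|\le C\big(|t_i-t_j|^{1/2}+|x-y|\big).
\end{equation}

\begin{lemma}\label{lem:w}
There is a Borel function $w\colon\bR^{1+d}\to\bR$ such that
\begin{gather}
\|w(0,\cdot)-v_h\|_\infty+\|w(T,\cdot)-\psi\|_\infty\le C\e,\label{eq:w1}\\
|w(s,y)-w(s',y')|\le C\big(\e+|y-y'|+|s-s'|/\e\big),\label{eq:w2}
\end{gather}
and, for all $(f,t,x)\in F\times[0,T]\times\bR^d$ and all $(s,y)\in\bR^{1+d}$,
\begin{equation}\label{eq:w3}
\frac{E\big[w(s+h,y+\xi^{f,t,x}_h)\big]-w(s,y)}h+g(f,t,x)\le C\Big(\e+\frac{|t-s|+|x-y|^2}\e\Big).
\end{equation}
\end{lemma}
\begin{proof}
\emph{Step 1.} Fix $(f,t,x)$, $0\le j<n$ and $y,y'\in\bR^d$. Write $X:=X^{f,j,y'}$, and realize $\xi:=\xi_h^{f,t,x}$ with the increments of $W$ and $\mathfrak p$ over $(t_j,t_{j+1}]$. Put
\[
D:=|x-y|^2+|t-t_j|+h,\qquad D':=D+|y-y'|^2 .
\]
By Condition~\ref{cond:1}, $E|\cc(f,s,X_s)-\cc(f,t,x)|^2\le CD'$ for $s\in[t_j,t_{j+1}]$. Thus, the difference $\Delta:=\xi-(X_{t_{j+1}}-y')$ satisfies $|E\Delta|\le Ch\sqrt{D'}$ and $E|\Delta|^2\le ChD'$. It follows that
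\[
E|y+\xi-X_{t_{j+1}}|^2=E|y-y'+\Delta|^2\le|y-y'|^2+ChD'.
\]
Similarly,
\[
\gamma:=hg(f,t,x)-E\int_{t_j}^{t_{j+1}}g(f,s,X_s)\,ds\le Ch\sqrt{D'}\le Ch(\e+D'/\e).
\]
Hence, there is $C_1=C_1(d,K,T)$ such that, for all $A\ge1$,
\begin{equation}\label{eq:onestep}
\frac A\e\,E|y+\xi-X_{t_{j+1}}|^2+\gamma\le\frac{A(1+C_1h)}\e|y-y'|^2+C_1Ah\Big(\e+\frac D\e\Big).
\end{equation}

\emph{Step 2.} For $0\le j\le n$, set $A_j:=(1+C_1h)^{n-j}\in[1,e^{C_1T}]$ and
\[
w_j(y):=\inf_{y'\in\bR^d}\Big\{u_j(y')+\frac{A_j}\e|y-y'|^2\Big\}.
\]
By \eqref{eq:ureg}, $w_j$ is $C$-Lipschitz and $u_j-C\e\le w_j\le u_j$. In the situation of Step~1, the definition of $w_{j+1}$, \eqref{eq:dp} and \eqref{eq:onestep} give
\begin{align*}
E[w_{j+1}(y+\xi)]+hg(f,t,x)&\le E\Big[u_{j+1}(X_{t_{j+1}})+\frac{A_{j+1}}\e|y+\xi-X_{t_{j+1}}|^2\Big]+hg(f,t,x)\\
&\le u_j(y')+\frac{A_j}\e|y-y'|^2+Ch\Big(\e+\frac D\e\Big).
\end{align*}
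Taking the infimum over $y'$, we obtain
\begin{equation}\label{eq:wj}
E[w_{j+1}(y+\xi)]+hg(f,t,x)\le w_j(y)+Ch(\e+D/\e).
\end{equation}

\emph{Step 3.} We extend the sequence to all $j\in\bZ$. Let $\bar w_0$ and $\bar w_n$ be standard mollifications of $w_0$ and $w_n$ at the scale $\e$. For $i\in\{0,n\}$, we have $|\bar w_i-w_i|\le C\e$, $|\nabla\bar w_i|\le C$ and $|\nabla^2\bar w_i|\le C/\e$. By Dynkin's formula,
\[
|E[\bar w_i(y+\xi)]-\bar w_i(y)|+h|g(f,t,x)|\le Ch/\e .
\]
Define
\[
w_j:=\bar w_0+C_2\Big(\e+\frac{|t_j|}\e\Big)\ \text{ for }j<0,\qquad w_j:=\bar w_n-C_2\Big(\e+\frac{t_j-T}\e\Big)\ \text{ for }j>n .
\]
If $C_2=C_2(d,K,T)$ is large, then \eqref{eq:wj} also holds for $j<0$ and for $j\ge n$, even without its last term.

Finally, put $w(s,\cdot):=w_j$ for $s\in[t_j,t_{j+1})$. As $h\le\e^2$ and $|s-s'|^{1/2}\le\e+|s-s'|/\e$, the three claims follow from \eqref{eq:ureg} and \eqref{eq:wj}.
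\end{proof}

\subsection{Factorization of the Mollifier}
For $z\in\bR^d$, write $\tilde z:=(0,z/\e)$. Let $\kappa$ be the image under $z\mapsto\tilde z$ of the measure
\[
\frac{\e^2}{2K^2}\,1_{\{|z|>\e\}}\,\nu^*(dz).
\]
Both its mass and its second moment are at most $\frac12$. Thus, $\kappa^{*j}$ has mass at most $2^{-j}$ and second moment at most $j^22^{-j}$. Together with \eqref{eq:tail}, this shows that the weight $m:=\sum_{j\ge0}\kappa^{*j}*m_5$ satisfies
\begin{equation}\label{eq:m}
m\ge m_5,\qquad\kappa*m\le m,\qquad\int\big(1+|\tau|+|\zeta|^2\big)\,m(\tau,\zeta)\,d\tau\,d\zeta\le C .
\end{equation}
Let $\rho$ be the density from Lemma~\ref{lem:moll} for this weight. It does not depend on $(f,t,x)$.

Now fix $(f,t,x)$ and drop it from the notation. In law, we can decompose $\xi=\xi'+\xi''$ into independent L\'evy processes, where $\xi''$ is the compound Poisson process whose L\'evy measure is the restriction of $(\nu-\nu^*)^+$ to $\{|z|>\e\}$. Let $U$ be uniformly distributed on $[0,h]$ and independent of both. Then
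\begin{equation}\label{eq:rare}
P(\xi_U\ne\xi'_U)\le h\Lambda(\e).
\end{equation}

The following lemma is the key step of the proof.

\begin{lemma}\label{lem:factor}
There is $C_0=C_0(d,K)\ge1$ with the following property. If $\e\ge C_0\sqrt h$, then there exists a probability density $\rho'\in\bB_m$ with $\|\rho'\|_m\le C$ such that $\rho$ is the convolution of $\rho'$ with the law of $(U/\e^2,\xi'_U/\e)$.
\end{lemma}
\begin{proof}
Let $Y_s:=(sh/\e^2,\xi'_{sh}/\e)$ and $b':=b-\int_{|z|>\e}z\,\nu(dz)$. Notice that $|b'|\le2K^2/\e$. The generator of the semigroup $\phi\mapsto E[\phi(\cdot-Y_s)]$ is
\begin{align*}
B\phi={}&-\frac h{\e^2}\partial_\tau\phi-\frac h\e\langle b',\nabla\phi\rangle+\frac h{2\e^2}\tr[\sigma\sigma^*\nabla^2\phi]\\
&+h\int_{|z|\le\e}\Big[\phi(\cdot-\tilde z)-\phi+\frac{\langle z,\nabla\phi\rangle}\e\Big]\nu(dz)+h\int_{|z|>\e}\big[\phi(\cdot-\tilde z)-\phi\big](\nu\wedge\nu^*)(dz).
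\end{align*}
Let $\phi\in\bB_m$. By Lemma~\ref{lem:moll}~(i), Taylor's theorem and \eqref{eq:weight}, each of the first four terms is bounded by $Ch\e^{-2}\|\phi\|_m\,m$. By \eqref{eq:m}, the last one is bounded by
\[
\frac{2K^2h}{\e^2}\,\|\phi\|_m\,(\kappa*m+m)\le\frac{4K^2h}{\e^2}\,\|\phi\|_m\,m .
\]
Since $B$ is a Fourier multiplier, it is a bounded operator on $\bB_m$ with $\|B\|\le Ch/\e^2$, where $C$ depends only on $d$ and $K$.

The functions $e^{sB}\phi$ and $E[\phi(\cdot-Y_s)]$ have the same Fourier transform, so they coincide. Therefore, convolution with the law of $Y_{U/h}$ acts on $\bB_m$ as
\[
\int_0^1e^{sB}\,ds=1+Q,\qquad\|Q\|\le e^{\|B\|}-1 .
\]
If $C_0$ is large, then $\|Q\|\le\theta$. By Lemma~\ref{lem:moll}~(ii), the function $\rho':=(1+Q)^{-1}\rho$ is nonnegative and $\|\rho'\|_m\le C$. Integrating $\rho=(1+Q)\rho'$ shows that $\int\rho'=1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:1}}
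Clearly, $v_h\le v$. Both functions differ from $\psi$ by at most $C$, so the claim is trivial if $C_0\e>1$. Otherwise we replace $\e$ by $C_0\e$, which is possible because $\Lambda$ is nonincreasing. Thus, we may assume that $C_0\sqrt h\le\e\le1$.

Let $w$ be as in Lemma~\ref{lem:w}, and let $\phi\in\bB_m$ be a probability density with $\|\phi\|_m\le C$. The derivatives of $w^\phi$ are obtained by differentiating $\phi$ in \eqref{eq:smooth}, and the derivatives of $\phi$ have integral zero. Hence, \eqref{eq:w2}, \eqref{eq:m} and Lemma~\ref{lem:moll}~(i) give
\begin{equation}\label{eq:der}
|w^\phi-w|\le C\e,\qquad|\nabla w^\phi|\le C,\qquad|\partial_tw^\phi|+|\nabla^2w^\phi|\le C/\e .
\end{equation}

Fix $(f,t,x)\in F\times[0,T]\times\bR^d$, write $\cL:=\cL^{f,t,x}$, and take $\rho'$ from Lemma~\ref{lem:factor}. By \eqref{eq:der}, $\|\cL w^{\rho'}\|_\infty\le C/\e$. We apply \eqref{eq:w3} at $(s,y)=(t+\e^2\tau,x+\e\zeta)$ and integrate against the \emph{nonnegative} density $\rho'$. By Dynkin's formula and \eqref{eq:m},
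\[
E\big[\cL w^{\rho'}(t+U,x+\xi_U)\big]=\frac{E\big[w^{\rho'}(t+h,x+\xi_h)\big]-w^{\rho'}(t,x)}h\le C\e-g(f,t,x).
\]
On the other hand, Lemma~\ref{lem:factor} says that $w^\rho(s,y)=E[w^{\rho'}(s+U,y+\xi'_U)]$ for all $(s,y)$. As $\cL$ commutes with translations,
\[
\cL w^\rho(t,x)=E\big[\cL w^{\rho'}(t+U,x+\xi'_U)\big].
\]
By \eqref{eq:rare}, the two expectations of $\cL w^{\rho'}$ differ by at most $Ch\Lambda(\e)/\e$. We conclude that
\[
\cL^{f,t,x}w^\rho(t,x)+g(f,t,x)\le\delta:=C\Big(\e+\frac{h\Lambda(\e)}\e\Big).
\]

The function $w^\rho$ does not depend on $(f,t,x)$. For every control, It\^o's formula and \eqref{eq:der} therefore yield
\[
E\Big[w^\rho(T,X_T)+\int_0^Tg(f_t,t,X_t)\,dt\Big]\le w^\rho(0,x)+T\delta .
\]
By \eqref{eq:w1} and \eqref{eq:der}, this implies $v(x)\le v_h(x)+C\e+T\delta$, which is the claim.\qed

\section{Proof for the Central Limit Theorem}\label{sec:pf2}
In this section, $C$ denotes constants that depend only on $d$ and $K$. We set $h:=1/n$, $t_j:=jh$ and $\e:=R\sqrt h$, where $R=R(d,K)\ge1$ is chosen in Lemma~\ref{lem:div}. Let $m:=m_q$, and let $\rho$ be the density from Lemma~\ref{lem:moll} for this weight. For $\mu\in\cM$ and a random vector $\xi$ with law $\mu$, define
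\[
\cL_\mu\varphi:=\partial_t\varphi+\tfrac12\tr[a_\mu\nabla^2\varphi],\qquad\cD_\mu\varphi(t,x):=\frac{E[\varphi(t+h,x+\sqrt h\,\xi)]-\varphi(t,x)}h .
\]
Notice that $E|\xi|^2\le K$.

\subsection{Division by the Heat Operator}
\begin{lemma}\label{lem:div}
If $R$ is large enough, then for every $\mu\in\cM$ there are nonnegative functions $\rho',\rho''\in\bB_m$ such that, for all bounded Borel functions $w$ on $\bR^{1+d}$,
\[
\cL_\mu w^\rho=\cD_\mu w^{\rho'},\qquad\cD_\mu w^\rho=\cL_\mu w^{\rho''}.
\]
\end{lemma}
\begin{proof}
Put $Z:=(R^{-2},\xi/R)$ and
\[
B\phi:=-\partial_\tau\phi+\tfrac12\tr[a_\mu\nabla^2\phi],\qquad B'\phi:=R^2\big(E[\phi(\cdot-Z)]-\phi\big).
\]
By \eqref{eq:smooth}, $\cL_\mu w^\phi=\e^{-2}w^{B\phi}$ and $\cD_\mu w^\phi=\e^{-2}w^{B'\phi}$ for $\phi\in\bB_m$. We will find an operator $Q$ on $\bB_m$ with
\begin{equation}\label{eq:Q}
B'=B(1+Q),\qquad\|Q\|\le C/R .
\end{equation}
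For large $R$, the claim then follows from Lemma~\ref{lem:moll}~(ii), with $\rho':=(1+Q)^{-1}\rho$ and $\rho'':=(1+Q)\rho$.

\emph{Step 1.} Let $\Gamma(\tau,\cdot)$ be the centered Gaussian density with covariance $\tau a_\mu$ for $\tau>0$, and set $\Gamma=0$ for $\tau\le0$. Then $B\Gamma=-\delta_0$. Hence, the smooth function $\Phi:=\Gamma*\chi$ satisfies $B\Phi=-\chi$. We claim that
\begin{equation}\label{eq:Phi}
|\partial_\tau^i\nabla^j\Phi|\le C_{ij}\,\rr^{-d-2i-j},\qquad i,j\ge0 .
\end{equation}
Indeed, $\Gamma$ is locally integrable and smooth away from the origin. By parabolic homogeneity, $|\partial_\tau^i\nabla^j\Gamma(y)|\le C_{ij}\|y\|^{-d-2i-j}$, where the constants are uniform because $K^{-1}\operatorname{Id}\le a_\mu\le K\operatorname{Id}$. With a smooth cutoff, split $\Gamma$ into an integrable function with compact support and a smooth function that satisfies the bounds \eqref{eq:Phi}. The convolution of the first part with $\chi$ is a Schwartz function. For the second part, the bounds are preserved, because $\rr(y-z)^{-1}\le\rr(z)\rr(y)^{-1}$.

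\emph{Step 2.} Let $P_y(z)$ be the Taylor polynomial of $z\mapsto\Phi(y-z)$ that consists of the terms $\partial_\tau^i\nabla^j\Phi(y)$ with $2i+j<q$. We show that
\begin{equation}\label{eq:taylor}
|\Phi(y-z)-P_y(z)|\le C\big(\|z\|^q+\|z\|^{d+q}\big)\,m(y).
\end{equation}
Write $z=(\tau,\zeta)$, and suppose first that $\|z\|\le\rr(y)/2$. Then $P_y(z)$ is the value at $\lambda=1$ of the Taylor polynomial of degree $q-1$ of
\[
[0,1]\ni\lambda\mapsto\Phi\big(y-(\lambda^2\tau,\lambda\zeta)\big).
\]
Along this curve, $\rr\ge\rr(y)/2$. By \eqref{eq:Phi}, the $q$-th derivative in $\lambda$ is bounded by a sum of terms $C\|z\|^l\rr(y)^{-d-l}$ with $q\le l\le2q$. Each of them is at most $C\|z\|^qm(y)$.

If $\|z\|>\rr(y)/2$, then $|\Phi(y-z)|\le C\le C\|z\|^{d+q}m(y)$. The terms of $P_y(z)$ are bounded by $C\|z\|^l\rr(y)^{-d-l}$ with $l<q$, which is again at most $C\|z\|^qm(y)$. This proves \eqref{eq:taylor}.

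\emph{Step 3.} The vector $\xi$ is centered with covariance $a_\mu$, and its third moments vanish if $q=4$. Therefore, $E[P_y(Z)]=\Phi(y)+R^{-2}B\Phi(y)$. Since $\|Z\|=(1+|\xi|)/R$, it follows from \eqref{eq:taylor} and Condition~\ref{cond:2} that the function $\Psi:=(B'-B)\Phi$ satisfies
\[
|\Psi(y)|=R^2\,\big|E[\Phi(y-Z)-P_y(Z)]\big|\le CR^{2-q}\,m(y).
\]
By \eqref{eq:tail}, $Q\phi:=-\Psi*\phi$ defines an operator on $\bB_m$ with $\|Q\|\le C/R$. Finally, $B\Psi=(B'-B)B\Phi=-(B'-B)\chi$, and so
\[
BQ\phi=\big((B'-B)\chi\big)*\phi=(B'-B)\phi,\qquad\phi\in\bB_m .
\]
This is \eqref{eq:Q}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:2}}
By translation, it suffices to estimate the difference at the origin, and we may assume that $\psi(0)=0$. Put $M:=\sqrt n$. Truncating $\psi$ at the levels $\pm M$ changes it by at most $|x|^2/M$. Both $I_n^n(\psi)(0)$ and $S_1(\psi)(0)$ are suprema over martingales with second moment at most $K$, so they change by at most $K/M$. Thus, we may also assume that $|\psi|\le M$.

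\emph{Step 1.} As the mollifier has unbounded support, we need supersolutions on all of $\bR^{1+d}$. Define $w(t,\cdot):=S_{1-t}(\psi)$ for $t\le1$ and
\[
w(1+s,x):=\begin{cases}\displaystyle\inf_{y\in\bR^d}\Big\{\psi(y)+\sqrt{s+|x-y|^2}\Big\}-(1+K)\sqrt s,&0\le s<M^2,\\[1mm] -(2+K)M,&s\ge M^2.\end{cases}
\]
Since $\psi$ is $1$-Lipschitz, the two definitions agree at time one, and $|w(1+s,\cdot)-\psi|\le C\sqrt s$. Moreover, $-(2+K)M\le w\le M$.

Let $\delta>0$, and let $\eta$ be a centered random vector with $E|\eta|^2\le K\delta$. By the concavity of the square root,
\begin{align*}
E\sqrt{s+\delta+|x+\eta-y|^2}-\sqrt{s+|x-y|^2}&\le\sqrt{s+(1+K)\delta}-\sqrt s\\
&\le(1+K)\big(\sqrt{s+\delta}-\sqrt s\big).
\end{align*}
Consequently,
\begin{equation}\label{eq:super}
E[w(t+\delta,x+\eta)]\le w(t,x),\qquad t\ge1 .
\end{equation}
If $\eta$ is Gaussian with covariance $\delta a_\mu$, the semigroup property of $S$ gives the same inequality for $t+\delta\le1$. By splitting at time one, it then holds for all $t\in\bR$. Mollifying and letting $\delta\to0$, we obtain
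\begin{equation}\label{eq:s1}
\cL_\mu w^\phi\le0\qquad\text{for all }\mu\in\cM\text{ and all nonnegative }\phi\in\bB_m .
\end{equation}

Next, for $t\in[t_j,t_{j+1})$, set $\tilde w(t,\cdot):=I_n^{n-j}(\psi)$ if $j\le n$, and $\tilde w(t,\cdot):=w(t_j,\cdot)$ if $j>n$. By the definition of $I_n$ and \eqref{eq:super}, $\cD_\mu\tilde w\le0$ everywhere. Hence,
\begin{equation}\label{eq:s2}
\cD_\mu\tilde w^\phi\le0\qquad\text{for all }\mu\in\cM\text{ and all nonnegative }\phi\in\bB_m .
\end{equation}

\emph{Step 2.} The operators $S_t$ and $I_n$ preserve the class of $1$-Lipschitz functions $\varphi$. On this class, $|S_t(\varphi)-\varphi|\le\sqrt{Kt}$ and $|I_n^j(\varphi)-\varphi|\le\sqrt{Kjh}$. Thus, for $u\in\{w,\tilde w\}$, $t\in\{0,1\}$ and $x\in\bR^d$,
\[
|u(t+\e^2\tau,x+\e\zeta)-u(t,x)|\le C\big(M\wedge\e\,\rr(\tau,\zeta)\big).
\]
Using $\rho\le Cm$ and \eqref{eq:tail}, we get
\begin{equation}\label{eq:close}
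|u^\rho(t,x)-u(t,x)|\le\delta_n:=C\e\int_0^{M/\e}\big(1\wedge s^{2-q}\big)\,ds .
\end{equation}
Here, $\delta_n\le Cn^{-1/2}\log n$ for $q=3$, and $\delta_n\le Cn^{-1/2}$ for $q=4$.

\emph{Step 3.} By Lemma~\ref{lem:div} and \eqref{eq:s2}, $\cL_\mu\tilde w^\rho\le0$ for all $\mu\in\cM$. The function $\tilde w^\rho$ is smooth with bounded derivatives. It\^o's formula and \eqref{eq:close} give
\[
S_1(\psi)(0)\le S_1\big(\tilde w^\rho(1,\cdot)\big)(0)+\delta_n\le\tilde w^\rho(0,0)+\delta_n\le I_n^n(\psi)(0)+2\delta_n .
\]
Conversely, by Lemma~\ref{lem:div} and \eqref{eq:s1}, $\cD_\mu w^\rho\le0$ for all $\mu\in\cM$. This means that $I_n(w^\rho(t+h,\cdot))\le w^\rho(t,\cdot)$. Iterating and using \eqref{eq:close} again, we obtain
\[
I_n^n(\psi)(0)\le I_n^n\big(w^\rho(1,\cdot)\big)(0)+\delta_n\le w^\rho(0,0)+\delta_n\le S_1(\psi)(0)+2\delta_n .
\]
The theorem follows.\qed

\begin{thebibliography}{99}
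\bibitem{BJ} G.~Barles and E.~R.~Jakobsen. Error bounds for monotone approximation schemes for parabolic Hamilton--Jacobi--Bellman equations. \emph{Math. Comp.} 76, 2007.
\bibitem{BJKL} J.~Blessing, L.~Jiang, M.~Kupper and G.~Liang. Convergence rates for Chernoff-type approximations of convex monotone semigroups. arXiv preprint, 2023.
\bibitem{CN} D.~Criens and L.~Niemann. Nonlinear semimartingales and Markov processes with jumps. arXiv preprint, 2023.
\bibitem{DHP} L.~Denis, M.~Hu and S.~Peng. Function spaces and capacity related to a sublinear expectation: application to $G$-Brownian motion paths. \emph{Potential Anal.} 34, 2011.
\bibitem{DKN} R.~Denk, M.~Kupper and M.~Nendel. A semigroup approach to nonlinear L\'evy processes. \emph{Stochastic Process. Appl.} 130, 2020.
\bibitem{ENJ} N.~El~Karoui, D.~Nguyen and M.~Jeanblanc-Picqu\'e. Compactification methods in the control of degenerate diffusions: existence of an optimal control. \emph{Stochastics} 20, 1987.
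\bibitem{Ess} C.-G.~Esseen. Fourier analysis of distribution functions. \emph{Acta Math.} 77, 1945.
\bibitem{FPSS} X.~Fang, S.~Peng, Q.-M.~Shao and Y.~Song. Limit theorems with rate of convergence under sublinear expectations. \emph{Bernoulli} 25, 2019.
\bibitem{HL} S.~Huang and G.~Liang. A monotone scheme for $G$-equations with application to the explicit convergence rate of robust central limit theorem. arXiv preprint, 2019.
\bibitem{JPR} E.~R.~Jakobsen, A.~Picarelli and C.~Reisinger. Improved order $1/4$ convergence for piecewise constant policy approximation of stochastic control problems. \emph{Electron. Commun. Probab.} 24, 2019.
\bibitem{K99} N.~V.~Krylov. Approximating value functions for controlled degenerate diffusion processes by using piece-wise constant policies. \emph{Electron. J. Probab.} 4, 1999.
\bibitem{K00} N.~V.~Krylov. On the rate of convergence of finite-difference approximations for Bellman's equations with variable coefficients. \emph{Probab. Theory Related Fields} 117, 2000.
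\bibitem{K20} N.~V.~Krylov. On Shige Peng's central limit theorem. \emph{Stochastic Process. Appl.} 130, 2020.
\bibitem{NR} M.~Nendel and M.~R\"ockner. Upper envelopes of families of Feller semigroups and viscosity solutions to a class of nonlinear Cauchy problems. \emph{SIAM J. Control Optim.} 59, 2021.
\bibitem{NN} A.~Neufeld and M.~Nutz. Nonlinear L\'evy processes and their characteristics. \emph{Trans. Amer. Math. Soc.} 369, 2017.
\bibitem{Nis} M.~Nisio. On a non-linear semi-group attached to stochastic optimal control. \emph{Publ. Res. Inst. Math. Sci.} 12, 1976.
\bibitem{Peng} S.~Peng. \emph{Nonlinear Expectations and Stochastic Calculus under Uncertainty}. Springer, 2019.
\bibitem{Song} Y.~Song. Normal approximation by Stein's method under sublinear expectations. \emph{Stochastic Process. Appl.} 130, 2020.
\end{thebibliography}

\end{document}
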